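\documentclass[a4paper,leqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\newcommand{\bn}{\mathbb N}
\newcommand{\br}{\mathbb R}
\newcommand{\bz}{\mathbb Z}
\newcommand{\be}{\mathbb E}
\newcommand{\bp}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\lip}{\operatorname{Lip}}
\newcommand{\cconv}{\overline{\operatorname{conv}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{problem}{Problem}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\begin{document}

\title{A test space for asymptotic uniform convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact metric space $K$ is constructed such that a reflexive Banach space admits an equivalent asymptotically uniformly convex norm if and only if it contains no bi-Lipschitz copy of $K$. No unconditionality is assumed, and in this generality the countably branching diamond graphs are known to fail. More generally, the Banach spaces that contain $K$ are exactly those whose unit ball survives all finite iterates of a slicing derivation at some fixed scale. The construction also yields, for every $q\in(1,\infty)$, a metric inequality that characterizes the separable reflexive spaces with an equivalent asymptotically uniformly convex norm of power type $q$. This answers, for separable spaces, a problem of Baudier and Lancien.
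\end{abstract}

\maketitle

\section{Introduction}
For metric spaces $M$ and $Y$, let $c_Y(M)$ be the infimum of $\lip(f)\lip(f^{-1})$ over the injective maps $f\colon M\to Y$. Thus $c_Y(M)<\infty$ means that $M$ bi-Lipschitzly embeds into $Y$. One calls $M$ a \emph{test space} for a property, within a class of Banach spaces, if the members $X$ of the class with this property are exactly those with $c_X(M)=\infty$. Throughout, $X$ is a real infinite-dimensional Banach space with closed unit ball $B_X$ and unit sphere $S_X$.

\begin{defn}
The norm of $X$ is \emph{asymptotically uniformly convex} (a.u.c.) if
$$\bar\delta_X(t):=\inf_{x\in S_X}\ \sup_{\dim(X/Y)<\infty}\ \inf_{y\in S_Y}\|x+ty\|-1$$
is positive for all $t>0$, where $Y$ ranges over closed subspaces. It is \emph{$q$-a.u.c.} if $\bar\delta_X(t)\ge\gamma t^q$ for some $\gamma>0$ and all $t\in(0,1]$.
\end{defn}

Baudier, Kalton, and Lancien \cite{BKL} proved that, among reflexive spaces, the countably branching tree is a test space for being both a.u.c.\ renormable and asymptotically uniformly smooth (a.u.s.) renormable. This conjunction amounts to renormability with property $(\beta)$, and Baudier and Zhang \cite{BZ} found the sharp distortion estimates. The convexity half alone is characterized by the countably branching diamonds among reflexive spaces with an unconditional asymptotic structure \cite{BCD}. A recent example \cite{OAI} shows that the diamonds do not characterize it among all reflexive spaces.

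\medskip

The main result of this article is that a test space nevertheless exists: \emph{there is a compact metric space $K$ such that a reflexive space $X$ is a.u.c.\ renormable if and only if $c_X(K)=\infty$} (Theorem \ref{main}). The linear invariant that $K$ detects makes sense in every Banach space.

\begin{defn}
For a closed bounded convex set $A\subset X$ and $\ep>0$ let
$$\partial_\ep A:=\bigcap_{F\subset X\text{ finite}}\cconv\big(A\setminus(F+\ep B_X)\big).$$
Denote by $\partial_\ep^k$ the $k$-th iterate, and put $\ep_k(X):=\sup\{\ep>0\colon\partial_\ep^kB_X\ne\emptyset\}$.
\end{defn}

\noindent In words, $\partial_\ep$ removes the open slices that can be covered by finitely many balls of radius $\ep$. It is increasing in $A$ and decreasing in $\ep$, and a renorming changes $\ep_k(X)$ by a factor bounded independently of $k$. Slicing derivations attached to measures of noncompactness were studied by Lancien, Proch\'azka, and Raja \cite{LPR}, in connection with the convex Szlenk index of \cite{GKL}.

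\smallskip

In Section \ref{lower} compact spaces $K_k$ are constructed, and $K$ is obtained by putting them side by side. It is shown that $c_X(K_k)\ge 1/(2\ep_k(X))$ whenever $X$ has the Radon--Nikod\'ym property (RNP). Repeated substitution along edges is familiar from the work of Johnson and Schechtman \cite{JS}, and the use of the resulting martingales of difference quotients follows Ostrovskii \cite{Os}.

\smallskip

Section \ref{upper} contains the converse. If $X$ is not superreflexive, then $c_{X\oplus X}(K_k)=O(1/\ep_k(X))$ and $c_X(K_k)=O(1/\ep_k(X)^2)$, with absolute constants.

\smallskip

The characterizations are derived in Section \ref{app}. Besides the main result, it is proved that an arbitrary Banach space $X$ contains $K$ if and only if $\inf_k\ep_k(X)>0$. Finally, Baudier and Lancien \cite[Problem 40]{BL} ask for a purely metric characterization of the reflexive spaces with an equivalent $q$-a.u.c.\ norm. Theorem \ref{power} gives one for separable spaces, with no loss in the exponent.

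\section{Embeddability into spaces with the Radon--Nikod\'ym property}\label{lower}

Products of metric spaces carry the maximum metric. The distance on a circle $\br/L\bz$ is written $|s-s'|$, and $h(s):=\dist(s,2\bz)$.

\subsection{Necklaces and blocks}
Fix an integer $N\ge10^6$ and put
$$R:=N^2,\qquad\kappa:=N^{-4}.$$
For $m\ge1$ the \emph{necklace} $H_m$ is the set $(\br/8m\bz)\times\{1,\dots,N\}$ in which $(s,a)$ and $(s,a')$ are identified when $h(s)=0$. Its metric is
$$d_m\big((s,a),(s',a')\big):=\max\big\{|s-s'|,\ \|h(s)\mathbf 1_{\{a\}}-h(s')\mathbf 1_{\{a'\}}\|_{\ell_\infty^N}\big\}.$$
A point $(s,a)$ is a \emph{vertex} if $s$ is an integer, and an \emph{inner point} if $\dist(s,\bz)\ge\kappa$. The set $V_m$ of vertices has $4m(N+1)$ elements. A vertex is at distance at least $\kappa$ from every other vertex and from every inner point.

Let $I$ be a compact interval and $0<\rho\le\kappa|I|$. Put $\lambda_0=\rho$, and choose positive numbers $(\lambda_m)_{m\ge1}$ such that $|I|$ is an integer multiple of each $(R+1)\lambda_m$ and
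\begin{equation}\label{tails}
r_m:=\sum_{j>m}j\lambda_j\le2^{-m}N^{-6}\lambda_m\qquad(m\ge0).
\end{equation}
Consider the compact set
$$C:=\{y\in[0,\rho]\colon\dist(y,N\lambda_m\bz)\ge r_m\text{ for all }m\ge1\}.$$
The $m$-th condition removes measure at most $6\rho r_m/\lambda_m$, so $C$ has Lebesgue measure $|C|>0$. Fix a countable dense subset $C_0$ of $C$.

Let $\Omega:=\prod_{m\ge1}V_m$. Let $Z$ consist of $\Omega$ and of the finite sequences $(z_1,\dots,z_m)\in V_1\times\dots\times V_{m-1}\times H_m$ whose last term is an inner point. Two distinct elements $z,z'\in Z$ differ at a first index $m$, where both are defined. Set
$$d_Z(z,z'):=\lambda_md_m(z_m,z'_m).$$
Since $4r_m\le\kappa\lambda_m$, this is a totally bounded metric, of diameter at most $\rho$. The space
$$Q:=I\times C\times Z$$
is called a \emph{block} over $I$, of \emph{type} $N$ and \emph{width} $\rho$.

\smallskip

Countably many curves in $Q$ are now singled out. For $1\le a\le N$ let $\psi_a\colon\br\to[0,1]$ be the continuous $3N$-periodic function that is affine between consecutive integers, vanishes at the integers congruent to $3a-2$ or $3a-1$ modulo $3N$, and equals $1$ at the other integers. Note that
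\begin{equation}\label{switch}
\max\{\psi_a,\psi_{a'}\}=1\quad\text{for }a\ne a'.
\end{equation}
Choose a \emph{level} $m\ge1$, a \emph{prefix} $(z_1,\dots,z_{m-1})$ of vertices, a \emph{shift} $i\in\bz/4m\bz$, a \emph{label} $a\le N$, and a \emph{height} $y\in C_0$ with $\psi_a(y/(N\lambda_m))=0$. Put $t_j:=\min I+j(R+1)\lambda_m$. Let $s\colon I\to\br/8m\bz$ increase affinely from $2(i+j)$ to $2(i+j)+1$ on $[t_j,t_j+\lambda_m]$, and then to $2(i+j)+2$ on $[t_j+\lambda_m,t_{j+1}]$. The \emph{strand} with these data is the isometric map
$$t\mapsto\big(t,y,(z_1,\dots,z_{m-1},(s(t),a))\big),\qquad t\in I,\quad\dist(s(t),\bz)\ge\kappa.$$
Its domain has measure $(1-2\kappa)|I|$. Its restrictions to the components of this domain are called \emph{segments}. A segment is \emph{fast} if $s'=1$ on it, and \emph{slow} if $s'=1/R$. The fast segments account for the proportion $1/(R+1)$ of the domain.

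\subsection{The spaces $K_k$}
Let $k\in\bn\cup\{\infty\}$. Put $N_j:=10^6k$ if $k$ is finite, and $N_j:=10^62^j$ if $k=\infty$. Start with $Q_0:=[0,1]$, regarded both as a block and as a fast segment of \emph{generation} $0$, and add new blocks by two rules.
\begin{enumerate}[(a)]
\item A fast segment of generation $j<k$ carries one block of type $N$ for each $N\ge N_j$.
\item A slow segment of a block of type $N$ carries one block of type $N$.
\end{enumerate}
The interval of a block is the domain of the segment that carries it. The \emph{$N$-th cluster} of a fast segment $e$ consists of the block of type $N$ carried by $e$, which has \emph{depth} $1$, and of the blocks of depth $2,3,\dots$ obtained from it by repeating (b). The fast segments in the clusters of $e$ are the \emph{successors} of $e$. Their generation is one more than that of $e$.

Each block calls for countably many new ones, so the blocks can be created in a single sequence $Q_0,Q_1,\dots$, each one after its parent. Put $\rho_0=1$ and choose the width $\rho_n$ of $Q_n$ so that, in addition, $\rho_n\le\rho_{n-1}/100$.

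If $e$ carries $Q_n$, then the \emph{shadow} of $(t,y,z)\in Q_n$ in the parent block is $e(t)$. By iteration a point has a shadow in every ancestor of its block, the block itself included. For a point $P$ and $n\ge1$, let $\pi_n(P)$ be the $(y,z)$-coordinate of its shadow in $Q_n$. If there is no such shadow, let $\pi_n(P)$ be one extra point, at distance $\rho_n$ from all pairs $(y,z)$. On the disjoint union of the blocks define the metric
$$d(P,P'):=\max\Big\{|t-t'|,\ \sup_{n\ge1}d\big(\pi_n(P),\pi_n(P')\big)\Big\},$$
where $t,t'$ are the first coordinates of $P,P'$. Segments are isometric, so $d$ extends the metric of each block. For points in different blocks,
\begin{equation}\label{metric}
d(P,P')=\max\{d(\bar P,\bar P'),\rho_n\}.
\end{equation}
Here $\bar P,\bar P'$ are the shadows in the last common ancestor, and $n$ is the least index such that exactly one of $P,P'$ has a shadow in $Q_n$. Every point is within $\rho_{n+1}$ of $Q_0\cup\dots\cup Q_n$. Hence the completion $K_k$ of the union is compact, and its diameter is $1$.

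Finally, let $K$ be the disjoint union of the spaces $(K_k,10^{-k}d)$, $k\in\bn$, and of one more point $*$. A point of $K_k$ is at distance $10^{-k}$ from $*$ and from every point of $K_l$ with $l>k$. The space $K$ is compact, and
\begin{equation}\label{single}
c_X(K)<\infty\iff\sup_{k\in\bn}c_X(K_k)<\infty.
\end{equation}
Indeed, embeddings of bounded distortion can be normalized to maps $f_k\colon K_k\to B_X$ with $\lip(f_k)=1$. Fix $u\in S_X$, send $*$ to $0$, and use $10^{-k}(f_k+3u)$ on $K_k$.

\subsection{The lower bound}
Let $f$ be a Lipschitz map from $K_k$ into a metric space $Y$. For a block $Q\neq Q_0$ put
$$\sep_f(Q):=\liminf_{m\to\infty}\ \inf\frac{d_Y\big(f(t,y,z),f(t,y,z')\big)}{\lambda_m}.$$
The infimum is over $t\in I$, $y\in C$, and $z,z'\in\Omega$ that differ only at the index $m$, where $z_m=(s,a)$ and $z'_m=(s,a')$ with $s$ odd and $a\ne a'$. Such points are at distance $\lambda_m$. For a fast segment $e$ of generation less than $k$ put
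$$\sep_f(e):=\liminf_{N\to\infty}\ \inf\{\sep_f(Q)\colon Q\text{ is in the $N$-th cluster of }e\}.$$
When $Y$ is a Banach space, the \emph{velocity} of a segment $e$ with domain $[t,t']$ is
$$v(e):=\frac{f(e(t'))-f(e(t))}{t'-t}.$$

Strands with different labels run at different heights, so the metric does not compare their velocities directly. The next lemma says that differentiation in the variable $y$ restores the comparison at large levels.

\begin{lemma}[Strand spreading lemma]\label{spreading}
Let $X$ have the RNP and let $f\colon K_k\to X$ be $1$-Lipschitz. Let $Q$ be a block of type $N$ carried by a segment $e$. There is a random segment $e'$ of $Q$, taking finitely many values, such that
\begin{enumerate}[(i)]
\item $\bp(e'\text{ is fast})=1/(R+1)$;
\item $\|\be v(e')-v(e)\|\le6\kappa$;
\item if $0<2\ep<\sep_f(Q)-8\kappa$ and $F\subset X$ is finite, then
$$\bp\big(v(e')\in F+\ep B_X\mid e'\text{ is fast}\big)\le(1+\#F)/N.$$
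\end{enumerate}
\end{lemma}

\begin{proof}
For $(t,z)\in I\times\Omega$ extend $y\mapsto f(t,y,z)$ to $\br$, affinely on the bounded gaps of $C$ and by constants on the two unbounded ones. The extension is jointly continuous and $1$-Lipschitz in $y$. By the RNP it is an indefinite integral of its derivative $g(t,y,z)$ with respect to $y$. Put $g=0$ where the derivative does not exist. Then $g$ is bounded, strongly measurable, and zero for $y\notin[0,\rho]$.

Equip $\Omega$ with the product $\nu$ of the uniform probabilities. Given $m$, let $z\sim\nu$ and let $l\in\bz/4m\bz$ be uniform and independent of $z$. Denote by $z^l$, respectively $z^{l,a}$, the sequence obtained when $z_m$ is replaced by the vertex over $2l$, respectively by $(2l+1,a)$. Put
$$\Delta(t,y,z,l):=\sum_{a=1}^N\|g(t+\lambda_m,y,z^{l,a})-g(t,y,z^l)\|.$$
Then
\begin{equation}\label{defect}
J_m:=\int_{\min I}^{\max I-\lambda_m}\!\!\int_\br\be\Delta(t,y,z,l)\,dy\,dt\longrightarrow0\quad\text{as }m\to\infty.
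\end{equation}
This is clear if $g$ is replaced by a continuous function on the compact space $I\times[0,\rho]\times\Omega$. The laws of $z^l$ and $z^{l,a}$ are at most $(N+1)\nu$, uniformly in $m$, so \eqref{defect} follows by approximation in $L_1$.

Call a \emph{window} an interval $W=3N^2\lambda_m[n,n+1]$, $n\in\bz$, with $|W\setminus C|<N\lambda_m$. By the Lebesgue density theorem the windows have total length at least $|C|/2$ when $m$ is large. For each $a$, the function $\psi_a(\cdot/(N\lambda_m))$ vanishes on an open subinterval of $W$ of length $N\lambda_m$. Hence it vanishes at some $y_a\in W\cap C_0$.

Choose independently $z\sim\nu$ and, uniformly, a window $W$, a shift $i$, a number $\theta\in[0,\kappa\lambda_m]$, and an integer $0\le j<|I|/((R+1)\lambda_m)$. The variable $t_j+\theta$ has density at most $(R+1)/(\kappa|I|)$, and $i+j$ is uniform and independent of it. Therefore
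$$\be\int_W\Delta(t_j+\theta,y,z,i+j)\,dy\le\frac{R+1}{\kappa|I|}\cdot\frac{6N^2\lambda_m}{|C|}\,J_m.$$
Take $m$ so large that this is at most $\kappa\lambda_m/N$, and that the $m$-th infimum in the definition of $\sep_f(Q)$ is at least $\sep_f(Q)-\kappa$. By Markov's inequality one can fix $z,W,i,\theta$ so that
\begin{equation}\label{goodj}
\int_W\Delta(t_j+\theta,y,z,i+j)\,dy\le\kappa\lambda_m
\end{equation}
for all $j$ outside a set of proportion at most $1/N$.

Consider the $N$ strands of level $m$ with prefix $(z_1,\dots,z_{m-1})$, shift $i$, label $a$, and height $y_a\in W$. Choose $a$ uniformly, and then a segment $e'$ of that strand with probability proportional to its length. Assertion (i) is clear.

For (ii), add the increments of $f$ over the segments of one strand. The omitted parts of $I$ have total length $2\kappa|I|$, and each end of the strand is at distance $\rho\le\kappa|I|$ from its shadow. So the sum is within $4\kappa|I|$ of $|I|v(e)$. Thus $\|(1-2\kappa)\be v(e')-v(e)\|\le4\kappa$, which gives (ii).

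For (iii), let $j$ satisfy \eqref{goodj}, and write $t=t_j+\theta$, $l=i+j$, and
$$D_a(y):=f(t+\lambda_m,y,z^{l,a})-f(t,y,z^l).$$
Each $D_a$ oscillates by at most $\kappa\lambda_m$ on $W$, and $\|D_a(y_a)-D_{a'}(y_a)\|\ge(\sep_f(Q)-\kappa)\lambda_m$ for $a\ne a'$. The two ends of the $j$-th fast segment with label $a$ are within $\kappa\lambda_m$ of $(t,y_a,z^l)$ and within $2\kappa\lambda_m$ of $(t+\lambda_m,y_a,z^{l,a})$, respectively. Hence the increment of $f$ over this segment is within $3\kappa\lambda_m$ of $D_a(y_a)$. These $N$ segments have the same length, which is less than $\lambda_m$, so their velocities are $(\sep_f(Q)-8\kappa)$-separated. At most $\#F$ of them lie in $F+\ep B_X$, and (iii) follows.
\end{proof}

\begin{proposition}\label{step}
Let $X$ have the RNP and let $f\colon K_k\to X$ be $1$-Lipschitz. Let $e$ be a fast segment of generation less than $k$, and let $A$ be the closed convex hull of the velocities of its successors. Then $v(e)\in A$, and $v(e)\in\partial_\ep A$ whenever $0<2\ep<\sep_f(e)$.
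\end{proposition}

\begin{proof}
Apply Lemma \ref{spreading} to the block of type $N$ carried by $e$. As long as the selected segment is slow, apply it again to the block which that segment carries. Stop after at most $NR$ steps, and let $V\in B_X$ be the velocity of the last segment. Then $\|\be V-v(e)\|\le6\kappa NR=6/N$. The last segment is slow with probability $(1+1/R)^{-NR}\le2^{-N}$. Letting $N\to\infty$ gives $v(e)\in A$.

Let $0<2\ep<\sep_f(e)$ and let $F$ be finite. For large $N$, assertion (iii) applies at every step. So $V\in A\setminus(F+\ep B_X)$ outside an event of probability at most $\eta_N:=2^{-N}+(1+\#F)/N$. Therefore $v(e)$ is within $6/N+2\eta_N$ of the convex hull of this set, and one lets $N\to\infty$ again.
\end{proof}

\begin{theorem}\label{lowerbound}
If $X$ has the RNP and $k\in\bn$, then $c_X(K_k)\ge1/(2\ep_k(X))$.
\end{theorem}

\begin{proof}
Let $\lip(f)=1$ and $\lip(f^{-1})=D$, so that always $\sep_f(e)\ge1/D$. Let $A_j\subset B_X$ be the closed convex hull of the velocities of the fast segments of generation $j$. If $2\ep<1/D$, then $A_j\subset\partial_\ep A_{j+1}$ for $j<k$ by Proposition \ref{step}. Hence $\emptyset\ne A_0\subset\partial_\ep^kB_X$.
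\end{proof}

\section{Distortion in non-superreflexive spaces}\label{upper}

A point of $\partial_\ep A$ is nearly an average of points of $A$ that stay away from a given finite set. Such averages will be used to close up the necklaces. The difficulty is that the number of terms needed depends on $X$, while $K_k$ is fixed in advance. Thus in each block finitely many necklaces are too short. For these the labels are separated by an oscillation in the variable $y$, which the functions $\psi_a$ switch off along the strands. Oscillations at any finite number of scales can be stored in a non-superreflexive space, as follows.

A \emph{reservoir} of depth $n$ is a sequence $G_0,\dots,G_n$ of nonempty subsets of $B_X$, together with a vector $u_j(\alpha)$ for each $j<n$ and $\alpha\in G_j$, such that
$$1/8\le\|u_j(\alpha)\|\le1\qquad\text{and}\qquad\alpha+[-1,1]\,u_j(\alpha)\subset G_{j+1}.$$

\begin{lemma}[Reservoir lemma]\label{reservoir}
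Let $X$ be non-superreflexive, let $E_0\subset X$ be finite-dimensional, and let $d,n\in\bn$. There are finite-dimensional subspaces $E_1,\dots,E_d$, each containing a reservoir of depth $n$, such that $\|x_0+\dots+x_d\|\ge\frac14\max_i\|x_i\|$ whenever $x_i\in E_i$.
\end{lemma}

\begin{proof}
Let $L=2^{n+2}$. By a theorem of James \cite{Ja} there are $x_1,\dots,x_L\in B_X$ and $x_1^*,\dots,x_L^*\in B_{X^*}$ with $x_i^*(x_l)=1/2$ for $i\le l$ and $x_i^*(x_l)=0$ for $i>l$. Let $G_j$ consist of the convex combinations $\alpha=\sum\mu_lx_l$ with all $\mu_l\le2^j/L$. Given such an $\alpha$, let $l_0$ be a median of $\mu$. Put $\sigma_l=-1$ for $l<l_0$ and $\sigma_l=1$ for $l>l_0$, and choose $\sigma_{l_0}\in[-1,1]$ with $\sum\sigma_l\mu_l=0$. The vector $u=\sum\sigma_l\mu_lx_l$ satisfies $\alpha+[-1,1]u\subset G_{j+1}$ and $x^*_{l_0+1}(u)=\frac12\sum_{l>l_0}\mu_l\ge\frac18$.

Subspaces of finite codimension are also non-superreflexive. Having chosen $E_0,\dots,E_i$, take a closed subspace $Y_i$ of finite codimension such that $\|x\|\le2\|x+y\|$ for $x\in E_0+\dots+E_i$ and $y\in Y_i$. Then choose $E_{i+1}$ in $Y_0\cap\dots\cap Y_i$.
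\end{proof}

Let $X$ be non-superreflexive and $k\in\bn$. Apply the lemma with $E_0=\{0\}$, $d=5$, and $n=k$, and let $(G^i_j)_{j\le k}$ be the reservoir in $E_i$. Equip $E:=E_1\oplus\dots\oplus E_5$ with the maximum norm $|\cdot|$, so that $|g|/4\le\|g\|\le5|g|$. On $E\oplus X$ consider the norm and the smaller seminorm
$$\|(g,x)\|:=\max\{|g|,\|x\|\},\qquad\|(g,x)\|_*:=\max\{|g|,\dist(x,E)\}.$$

\begin{proposition}\label{embedding}
If $\ep\ge1/(3k)$ and $\partial_\ep^kB_X\ne\emptyset$, then there is a map $f\colon K_k\to E\oplus X$ such that
$$10^{-8}\ep\,d(P,P')\le\|f(P)-f(P')\|_*\le\|f(P)-f(P')\|\le25\,d(P,P').$$
\end{proposition}

\begin{proof}
Note that $\ep<1$. Put $A_j:=\partial_\ep^{k-j}B_X$, so that $\emptyset\ne A_0\subset\dots\subset A_k=B_X$. Bounded subsets of $E$ are totally bounded. Hence for $j<k$ and finite $F\subset X$,
\begin{equation}\label{mazur}
A_j\subset\cconv\{b\in A_{j+1}\colon\dist(b,F+E)\ge\ep/2\}.
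\end{equation}
Fix unit vectors $w_4\in E_4$ and $w_5\in E_5$. The map $f$ is defined on $Q_0,Q_1,\dots$ in turn, and is affine on every segment. Each fast segment $e$ of generation $j$ receives an \emph{anchor} $x\in A_j$ such that
\begin{equation}\label{state}
v(e)=(\alpha_1+\alpha_2+\alpha_3+w_4,\ \xi),\qquad\alpha_i\in G^i_j,\qquad\|\xi-x\|\le j/k.
\end{equation}
On $Q_0$ take any affine map of this form.

Let $e$ satisfy \eqref{state} with $j<k$, and consider its $N$-th cluster. Put $w_i:=u_j(\alpha_i)/2$ for $i\le3$. A \emph{stock} is an $N$-tuple $(p_a)$ in $A_{j+1}$ with $\dist(p_a-p_{a'},E)\ge\ep/2$ for $a\ne a'$. Stocks exist by \eqref{mazur}. The block of depth $1$ receives any stock. The other blocks receive theirs in Claim \ref{velocities}.

Let $Q=Q_n$ be a block of depth $r$ in the cluster, with stock $(p_a)$ and carrying segment $\tilde e$. Let $(\gamma_m^1,\gamma_m^2)\colon\br/4m\bz\to\br^2$ parametrize the boundary of $[0,m]^2$ by arclength, starting at the origin. For $s\in\br/8m\bz$ put $\chi(s):=(s+h(s))/2\in\br/4m\bz$ and
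$$c_m(s):=\gamma_m^1(\chi(s))\,w_1+\gamma_m^2(\chi(s))\,w_2+(-1)^{r-1}h(s)\,w_3.$$
Arclength on the square is at most twice the $\ell_\infty^2$-distance, and $s=2\chi(s)-h(s)$. Since $1/16\le\|w_i\|\le1/2$, it follows that
\begin{equation}\label{circle}
|s-s'|/80\le|c_m(s)-c_m(s')|\le|s-s'|/2.
\end{equation}
Next, vectors $\omega_1,\dots,\omega_N\in X$ and a map $B\colon\br/8m\bz\to X$ are defined for each level $m$. By \eqref{mazur} there is $m_0$ with the following property. For every $m\ge m_0$ there are $b_l\in A_{j+1}$, $l\in\bz/4m\bz$, possibly with repetitions, such that $\dist(b_l-p_a,E)\ge\ep/2$ for all $l,a$, and whose average $\bar b$ satisfies $\|\bar b-x\|\le2^{-r}$.

\medskip

\noindent\textbf{Case 1.} $m\ge m_0$. Put $\omega_a:=p_a-x$. Let $B(0)=0$, and let $B$ be constant on $[2l,2l+1]$ and have derivative $b_l-\bar b$ on $[2l+1,2l+2]$. These derivatives sum to zero, so $B$ is well defined on the circle.

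\medskip

\noindent\textbf{Case 2.} $m<m_0$. Put $B:=0$. Apply Lemma \ref{reservoir} with $E_0=E$, once for the block $Q$, to get $N$ reservoirs of depth $m_0$. Fix $\beta_a^0$ in the initial set of the $a$-th one. For $y\in C$ and $z\in Z$ define recursively
\begin{align*}
\omega_a&:=\psi_a\big(y/(N\lambda_m)\big)\,u_{m-1}(\beta_a^{m-1}),\\
\beta_a^m&:=\beta_a^{m-1}+\mathbf 1_{\{a=a_m\}}\,h(s_m)\,\psi_a'\big(y/(N\lambda_m)\big)\,u_{m-1}(\beta_a^{m-1}),
\end{align*}
as long as $z_m=(s_m,a_m)$ is defined. The derivative exists because $y\notin N\lambda_m\bz$. Each $\beta_a^m$ lies in the $m$-th set of its reservoir, and so in $B_X$.

\medskip

In both cases $B$ is $2$-Lipschitz, the $\omega_a$ depend only on $m$, $y$ and $z_1,\dots,z_{m-1}$, and
\begin{equation}\label{omega}
\|\omega_a\|\le2,\qquad\dist(\omega_a-\omega_{a'},E)\ge\ep/32\quad(a\ne a').
\end{equation}
In Case 2 this uses \eqref{switch}. If $z_m=(s,a)$ put
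$$\varphi_m(y,z):=\big(c_m(s),\ h(s)\omega_a+B(s)\big),$$
and put $\varphi_m(y,z):=0$ if $z_m$ is undefined. Then $\|\varphi_m\|\le10m$. Finally, define
\begin{equation}\label{deff}
f(t,y,z):=f(\tilde e(t))+(yw_5,\ \rho_no_n)+\sum_{m\ge1}\lambda_m\varphi_m(y,z),
\end{equation}
where $o_n\in S_X$ is chosen below. The two claims do not depend on this choice.

\begin{claim}\label{velocities}
Stocks and anchors can be assigned so that \eqref{state} persists. All segments have velocity of norm at most $2$.
\end{claim}

\begin{proof}[Proof of Claim \ref{velocities}]\renewcommand{\qedsymbol}{}
Along a segment of $Q$ of level $m$ and label $a$, only $f(\tilde e(t))$ and $\lambda_m\varphi_m$ vary, and both are affine. In Case 2 one has $\omega_a=0$ on the segment, by the condition on its height.

Suppose that the segment is slow and lies over $[2l+1,2l+2]$. Since $\chi$ is constant there, the $E$-component of its velocity is that of $v(\tilde e)$ plus $(-1)^rw_3/R$. In Case 2 the $X$-component is unchanged, and the block carried by the segment receives the same stock. In Case 1 the $X$-component changes by
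$$\frac{b_l-p_a}{R}+\frac{x-\bar b}{R},$$
and the next block receives the stock in which $b_l$ replaces $p_a$. Thus the first term is the change in $R^{-1}\sum_ap_a$, and it telescopes. It follows that every segment carrying a block of the cluster has velocity $v(e)+(g,\zeta)$, where
$$g\in\{0,-w_3/R\},\qquad\|\zeta\|\le(2N+1)/R\le3/N\le1/k.$$

A fast segment of $Q$ has velocity $v(\tilde e)+(c_m',\omega_a)$. For $i\le3$ its $E_i$-component lies in $\alpha_i+[-2,2]w_i\subset G^i_{j+1}$. Its $X$-component is within $(j+1)/k$ of $p_a$ in Case 1, and of $x$ in Case 2. This point of $A_{j+1}$ is taken as its anchor. The bound on the velocities follows.
\end{proof}

\begin{claim}\label{oneblock}
For $P,P'\in Q$,
$$10^{-6}\ep\,d(P,P')\le\|f(P)-f(P')\|_*\le\|f(P)-f(P')\|\le22\,d(P,P').$$
\end{claim}

\begin{proof}[Proof of Claim \ref{oneblock}]\renewcommand{\qedsymbol}{}
By Claim \ref{velocities}, $f$ is $2$-Lipschitz in $t$.

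Fix $t$ and $z$, and let $y<y'$ in $C$. Let $\ell\ge1$ be the first index such that $[y,y']$ meets $N\lambda_\ell\bz$, so that $y'-y\ge2r_\ell$. In the series only the levels of Case 2 depend on $y$, and for $m\le\ell$ the vectors $\beta_a^{m-1}$ are the same for $y$ and $y'$. For such a level $m<\ell$ at which $z_m$ is defined,
$$\lambda_m\big(\varphi_m(y',z)-\varphi_m(y,z)\big)=\Big(0,\ \frac{y'-y}{N}\sum_{a=1}^N(\beta_a^m-\beta_a^{m-1})\Big).$$
These terms telescope to a vector of norm at most $2(y'-y)$. The level $\ell$ contributes at most $(y'-y)/N$, and the later levels at most $20r_\ell\le10(y'-y)$. The $E$-component of $f$ changes by $(y'-y)w_5$. So $f$ is $13$-Lipschitz in $y$.

Now fix $t$ and $y$, and let $z,z'$ first differ at $m$, with $z_m=(s,a)$ and $z'_m=(s',a')$. The vectors $\omega_1,\dots,\omega_N$ of level $m$ are the same for $z$ and $z'$. Put $\Phi:=\varphi_m(y,z)-\varphi_m(y,z')$. By \eqref{circle} and \eqref{omega} one has $\|\Phi\|\le6d_m(z_m,z'_m)$ and $\|\Phi\|_*\ge|s-s'|/80$. If $a\ne a'$, then also
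$$\|\Phi\|_*\ge\frac{\ep}{32}\max\{h(s),h(s')\}-4|s-s'|.$$
Together these give $\|\Phi\|_*\ge\ep\,d_m(z_m,z'_m)/11000$. The levels beyond $m$ contribute nothing if $z_m$ and $z'_m$ are both inner points. Otherwise $d_Z(z,z')\ge\kappa\lambda_m$, and by \eqref{tails} they contribute at most
$$20r_m\le20N^{-2}d_Z(z,z')\le10^{-10}\ep\,d_Z(z,z'),$$
since $N\ge10^6k$ and $\ep\ge1/(3k)$. Hence $f$ is $7$-Lipschitz in $z$, and
$$\|f(t,y,z)-f(t,y,z')\|_*\ge\ep\,d_Z(z,z')/22000.$$

The upper estimate follows. For the lower one let $P=(t,y,z)$, $P'=(t',y',z')$, and $S:=\|f(P)-f(P')\|_*$. The components in $E_4$ and $E_5$ give $|t-t'|\le S$ and $|y-y'|\le S$. Therefore $\|f(t,y,z)-f(t,y,z')\|_*\le16S$, which proves the claim.
\end{proof}

The estimates of Claim \ref{oneblock} obviously hold on $Q_0$ as well. By Riesz's lemma $S_X$ contains a sequence whose image in $X/E$ is $1$-separated. Only finitely many terms of this image are within $1/3$ of a given totally bounded set. Since the images of the blocks are totally bounded, $o_n$ can be chosen so that
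\begin{equation}\label{offset}
\|f(P)-f(P')\|_*\ge\rho_n/3\qquad\text{for }P\in Q_n,\ P'\in Q_0\cup\dots\cup Q_{n-1}.
\end{equation}

It remains to consider $P,P'$ in different blocks. Use the notation of \eqref{metric}, with $P$ the point that has a shadow in $Q_n$. By \eqref{deff}, passing from a point of $Q_i$ to its shadow in the parent block changes $f$ by at most $2\rho_i$, and $\sum_{i>n}2\rho_i\le\rho_n/49$. Apply \eqref{offset} to the shadow of $P$ in $Q_n$ and to $\bar P'$. This gives $\|f(P)-f(P')\|_*\ge\rho_n/4$. Moreover, $f(P)-f(P')$ is within $3\rho_n$ of $f(\bar P)-f(\bar P')$. Hence, by Claim \ref{oneblock},
$$\|f(P)-f(P')\|\le22\,d(\bar P,\bar P')+3\rho_n,\qquad10^{-6}\ep\,d(\bar P,\bar P')\le13\|f(P)-f(P')\|_*.$$
The required inequalities follow from \eqref{metric}, and they pass to the completion.
\end{proof}

\begin{theorem}\label{upperbound}
There is an absolute constant $\Gamma_0$ such that for every non-superreflexive space $X$ and every $k\in\bn$,
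$$c_{X\oplus_\infty X}(K_k)\le\frac{\Gamma_0}{\ep_k(X)}\qquad\text{and}\qquad c_X(K_k)\le\frac{\Gamma_0}{\ep_k(X)^2}.$$
\end{theorem}

\begin{proof}
If $(u_n)\subset S_X$ is $1$-separated and $F$ is finite, then both points $x\pm3\ep u_n$ lie outside $F+\ep B_X$ for large $n$. So $\partial_\ep(rB_X)\supset(r-3\ep)B_X$ for $r\ge3\ep$, and $\partial^k_{1/(3k)}B_X\ne\emptyset$. Thus Proposition \ref{embedding} applies with $\ep=\max\{\ep_k(X)/2,1/(3k)\}$, and this gives the first estimate.

For the second write $f=(f_E,f_X)$, put $c=10^{-8}\ep$, and consider the map $f_E+(c/200)f_X$ into $X$. It is $150$-Lipschitz. Let $d=d(P,P')$. If $|f_E(P)-f_E(P')|\ge cd$, then the images of $P$ and $P'$ are at distance at least $cd/4-25cd/200=cd/8$. Otherwise $\dist(f_X(P)-f_X(P'),E)\ge cd$, and they are at distance at least $c^2d/200$.
\end{proof}

\section{Applications}\label{app}

\subsection{Metric characterization of asymptotic uniform convexifiability}
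Let $X$ be reflexive. For a weakly compact set $A\subset X$, the Szlenk derivative $s_\ep A$ is the set of points of $A$ all of whose weak neighborhoods meet $A$ in a set of diameter greater than $\ep$. The following renorming theorem is due to Knaust, Odell, and Schlumprecht for separable spaces, and to Raja in general.

\begin{theorem}[\cite{KOS}, \cite{Ra}]\label{renorming}
Let $X$ be reflexive. If for every $\ep>0$ there is $k\in\bn$ with $s_\ep^kB_X=\emptyset$, then $X$ admits an equivalent a.u.c.\ norm.
\end{theorem}

The two derivations are compared by standard arguments (cf.\ \cite{GKL}, \cite{LPR}), which are included for completeness.

\begin{lemma}\label{compare}
Let $X$ be reflexive and $\ep>0$.
\begin{enumerate}[(i)]
\item $s_{4\ep}A\subset\partial_\ep A$ for every closed bounded convex set $A$.
\item If $0\le r\le1$ and $x\in\partial_\ep(rB_X)$, then $\|x\|\le r-\bar\delta_X(\ep/2)$.
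\end{enumerate}
Consequently, $X$ is a.u.c.\ renormable if and only if $\inf_k\ep_k(X)=0$.
\end{lemma}

\begin{proof}
(i) If $x\in A\setminus\partial_\ep A$, then some open slice of $A$ containing $x$ is covered by finitely many closed balls of radius $\ep$. Removing those balls that miss $x$ leaves a relative weak neighborhood of $x$ of diameter at most $4\ep$.

(ii) One may assume that $\delta:=\bar\delta_X(\ep/2)>0$. Let $y\in s_\ep(rB_X)$, and write $y=\|y\|u$ with $u\in S_X$. There is a weakly null net $(y_\iota)$ with $\|y_\iota\|>\ep/2$ and $\|y+y_\iota\|\le r$. Its distance to any closed subspace of finite codimension tends to zero. By the definition of $\delta$ and convexity, $\liminf\|u+y_\iota\|\ge1+\delta$. Since $\|u-y\|=1-\|y\|$, one gets $\|y\|\le r-\delta$.

If $\|x\|>r-\delta$, choose $x^*\in S_{X^*}$ and $\theta$ with $x^*(x)>\theta>r-\delta$. The weakly compact set $\{y\in rB_X\colon x^*(y)\ge\theta\}$ misses $s_\ep(rB_X)$, so it is covered by finitely many balls of radius $\ep$. Hence $x\notin\partial_\ep(rB_X)$.

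The last assertion follows by iterating (i) and (ii) and using Theorem \ref{renorming}.
\end{proof}

\begin{theorem}\label{general}
For every Banach space $X$ the following assertions are equivalent:
\begin{enumerate}[(i)]
\item $\inf_k\ep_k(X)=0$,
\item $\sup_{k\in\bn}c_X(K_k)=\infty$,
\item $c_X(K)=\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assertions (ii) and (iii) are equivalent by \eqref{single}. A superreflexive space has an equivalent uniformly convex norm \cite{En}, and such a norm is a.u.c. So if (i) fails, then $X$ is not superreflexive by Lemma \ref{compare}, and (ii) fails by Theorem \ref{upperbound}.

To deduce (ii) from (i) it suffices, by Theorem \ref{lowerbound}, to check that (i) implies the RNP (cf.\ \cite{HM}). Let $A\subset B_X$ be nonempty, closed, and convex, and let $\ep>0$. By (i), $\partial_\ep A\ne A$. So $A$ is the union of a proper closed convex subset and of finitely many closed convex sets of diameter at most $2\ep$. Adjoin the latter one at a time, taking closed convex hulls. At some step one finds $A=\cconv(A'\cup A'')$, where $A'\ne A$ is closed and convex and $A''$ has diameter at most $2\ep$. The Asplund--Namioka--Bourgain lemma \cite[Theorem 3.4.1]{Bo} says that such a set $A$ has a slice of diameter less than $3\ep$. Thus $A$ is dentable, and $X$ has the RNP.
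\end{proof}

The main result is the combination of Theorem \ref{general} and Lemma \ref{compare}.

\begin{theorem}\label{main}
A reflexive Banach space admits an equivalent asymptotically uniformly convex norm if and only if the compact metric space $K$ does not bi-Lipschitzly embed into it.
\end{theorem}

If $X$ is reflexive and $\bar\delta_X(t)\ge\gamma t^q$ on $(0,1]$, then Lemma \ref{compare} gives $\ep_k(X)\le2(\gamma k)^{-1/q}$, and therefore $c_X(K_k)\ge\frac14(\gamma k)^{1/q}$. In the other direction, $K$ embeds into the reflexive space of \cite{OAI}, in which the countably branching diamonds have unbounded distortion.

\subsection{Metric characterization of the power type}
The exact exponent is captured by an inequality on $K_\infty$. Its form is modeled on the umbel convexity inequalities of Baudier and Gartland \cite{BG}. A \emph{branch} of $K_\infty$ is a sequence $(e_j)_{j\ge0}$ of fast segments such that $e_0=Q_0$ and $e_{j+1}$ is a successor of $e_j$.

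\begin{defn}
A metric space $Y$ is \emph{strand $q$-convex} if there is $\Gamma<\infty$ such that every Lipschitz map $f\colon K_\infty\to Y$ satisfies
$$\inf_{(e_j)\text{ a branch}}\ \sum_{j=0}^\infty\sep_f(e_j)^q\le\Gamma^q\lip(f)^q.$$
\end{defn}

\noindent Only distances in $Y$ are involved, and the property passes to every metric space that bi-Lipschitzly embeds into $Y$.

The linear input is the tree characterization of a.u.s.\ renormability with a given power type, due to Causey \cite{Ca} (see also \cite[Theorem A]{CFL}). Applied to $X^*$ and combined with the duality of the two moduli, it reads as follows. Here $\tau n$ is the finite sequence $\tau$ followed by $n$, and $\preceq$ is the order of extension.

\begin{theorem}[\cite{Ca}, \cite{CFL}]\label{trees}
Let $1<q<\infty$, and let $X$ be a separable reflexive space with no equivalent $q$-a.u.c.\ norm. For every $\Lambda>0$ there is a family $(x^*_\tau)\subset B_{X^*}$, indexed by the nonempty finite sequences in $\bn$, such that every sequence $(x^*_{\tau n})_n$ is weakly null and, for all $(n_i)\in\bn^\bn$,
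$$\sup_{x\in B_X}\sum_{i=1}^\infty|x^*_{(n_1,\dots,n_i)}(x)|^q>\Lambda^q.$$
\end{theorem}

\begin{theorem}\label{power}
Let $1<q<\infty$. A separable reflexive Banach space admits an equivalent $q$-a.u.c.\ norm if and only if it is strand $q$-convex.
\end{theorem}

\begin{proof}
Suppose that $\bar\delta_X(t)\ge\gamma t^q$ on $(0,1]$, and let $f\colon K_\infty\to X$ be $1$-Lipschitz. By Proposition \ref{step} and Lemma \ref{compare}(ii), a fast segment $e_j$ has a successor $e_{j+1}$ with
$$\|v(e_{j+1})\|\ge\|v(e_j)\|+\gamma\big(\sep_f(e_j)/4\big)^q-2^{-j}.$$
Velocities lie in $B_X$, so the resulting branch satisfies $\sum_j\sep_f(e_j)^q\le3\cdot4^q/\gamma$.

\smallskip

Conversely, suppose that $X$ has no equivalent $q$-a.u.c.\ norm. Let $\Lambda>6$, and take $(x_\tau^*)$ from Theorem \ref{trees}. Stop each infinite sequence at its first initial segment $\tau$ for which some $x_\tau\in B_X$ satisfies $\sum_{\emptyset\ne\upsilon\preceq\tau}|x^*_\upsilon(x_\tau)|^q>\Lambda^q$. This gives a well-founded tree with a vector at each leaf. By recursion on the rank, pass to a subsequence of the children of every other node $\tau$, so that $x_{\tau n}$ converges weakly to some $x_\tau\in B_X$ and $\|x_{\tau n}-x_\tau\|$ converges to some $\sigma_\tau\ge0$. After passing to further subsequences one has, for $\tau$ of length $i$, for $\emptyset\ne\upsilon\preceq\tau$, and for $n\ne n'$,
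\begin{gather*}
|x^*_\upsilon(x_{\tau n}-x_\tau)|\le2^{-i},\qquad|x^*_{\tau n}(x_\tau)|\le2^{-i},\\
\|x_{\tau n}-x_\tau\|\le\sigma_\tau+2^{-i},\qquad\|x_{\tau n}-x_{\tau n'}\|\ge\sigma_\tau/2.
\end{gather*}
The last inequality uses the weak lower semicontinuity of the norm. If $\tau'$ is a leaf and $\tau n\preceq\tau'$, the first three give $|x^*_{\tau n}(x_{\tau'})|\le\sigma_\tau+3\cdot2^{-i}$. Therefore
\begin{equation}\label{leaf}
\Big(\sum_{\tau\prec\tau'}\sigma_\tau^q\Big)^{1/q}\ge\Lambda-6\qquad\text{for every leaf }\tau'.
\end{equation}

Define $f\colon K_\infty\to X$ by the construction of Proposition \ref{embedding}, keeping only the $X$-component, with $o_n=0$ and with $\varphi_m=0$ in Case 2. Anchors are now nodes of the tree. The segment $Q_0$ has anchor $\emptyset$ and velocity $x_\emptyset$. Let $e$ be a fast segment with anchor $\tau$. If $\tau$ is a leaf, put all $\varphi_m=0$ in the clusters of $e$, and let the successors keep the anchor.

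If $\tau$ is not a leaf, a stock consists of the vectors $p_a$ of $N$ distinct children of $\tau$. Take $x=x_\tau$, and take for the $b_l$ vectors of children outside the stock. Mazur's theorem replaces \eqref{mazur}. A successor of $e$ with label $a$ in Case 1 is anchored at the $a$-th child of the stock. A successor in Case 2 keeps the anchor $\tau$ if $\sigma_\tau>0$, and is anchored at any child of $\tau$ if $\sigma_\tau=0$.

By the computation in Claim \ref{velocities}, the distance from the velocity to the vector of the anchor grows by at most $3/N_j$ at generation $j$. It grows by at most $2^{-i}$ more when the anchor leaves a node $\tau$ of length $i$ with $\sigma_\tau=0$. So all velocities have norm at most $4$. The upper estimates in the proof of Proposition \ref{embedding} apply with this bound in place of $2$, and give $\lip(f)\le27$.

Let $e$ be anchored at a node $\tau$ that is not a leaf, and let $Q$ belong to a cluster of $e$. For $m\ge m_0$, the differences that appear in the definition of $\sep_f(Q)$ are exactly the vectors $\lambda_m(p_a-p_{a'})$. Hence $\sep_f(e)\ge\sigma_\tau/2$. Along a branch $(e_j)$ there are two possibilities. The anchor may stay forever at a node with $\sigma_\tau>0$, and then $\sum_j\sep_f(e_j)^q=\infty$. Otherwise it reaches a leaf after visiting all the ancestors of that leaf, and the sum is at least $((\Lambda-6)/2)^q$ by \eqref{leaf}. Since $\Lambda$ is arbitrary, $X$ is not strand $q$-convex.
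\end{proof}

The method does not address the smoothness half of the theorem of Baudier, Kalton, and Lancien. The following question, recorded in \cite{BCD}, is left open.

\begin{problem}
Is there a test space for a.u.s.\ renormability within the class of reflexive Banach spaces?
\end{problem}

\end{document}
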